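\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{main}{Theorem}

\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\inv}{^{-1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\CHn}{\CC H^n}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{Canonical divisors of nonpositively curved K\"ahler orbifolds}
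\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the variety $X$ underlying a compact K\"ahler orbifold of dimension $n$, for example a compact ball quotient. If the sectional curvature lies in $[-1,0]$ and the Ricci curvature is at most $-C\log n$, then $X$ is neither Fano nor Calabi-Yau. If the metric is polarised and negatively pinched and $n$ is large, then $K_X$ is big, so that canonical singularities alone force $X$ to be of general type. We also obtain general type for non-canonical singularities with bounded isotropy. Neither arithmeticity nor local symmetry is assumed.
\end{abstract}

\maketitle

\section{Introduction}
Modular varieties of large dimension tend to be of general type, even if the group has torsion. This was discovered by Y.-S.~Tai, E.~Freitag and D.~Mumford for the moduli space of abelian varieties (cf.\ \cite{Tai}). For orthogonal modular varieties it was proved by S.~Ma \cite{Ma}, building on the work of V.A.~Gritsenko, K.~Hulek and G.K.~Sankaran \cite{GHS}.

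For ball quotients $\Gamma\bs\CHn$ attached to an imaginary quadratic field the first step is due to N.~Behrens \cite{Beh}. He showed that the singularities are canonical if $n\geq13$ and the discriminant is not $-3$, $-4$ or $-8$. Y.~Maeda \cite{Mae} estimated the branch divisor by means of Prasad's volume formula. S.~Horinaga, Y.~Maeda and T.~Yamauchi \cite{HMY} then obtained general type in large even dimension, under a condition on the discriminant. Other signatures are treated in \cite{HM}. All these proofs depend on arithmetic. The theorem of B.~Bakker and J.~Tsimerman \cite{BT} does not, but it concerns torsion-free groups.

In this paper we show that, for compact quotients, the influence of torsion can be controlled by curvature. We consider quotients $X=\Gamma\bs M$, where $M$ is any simply connected complete K\"ahler manifold of nonpositive sectional curvature. Besides all compact quotients of bounded symmetric domains, arithmetic or not, this class contains spaces that are not locally symmetric in every dimension $n\geq2$ \cite{ST,GH}.

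The paper is organised as follows.

Section \ref{SecDef} contains the definitions and two estimates from comparison geometry. Their constants do not depend on $n$.

In section \ref{SecFix} we prove that the fixed loci with bounded codimension and bounded isotropy have exponentially small volume. The main point is that only polynomially many well separated fixed loci pass near a given point. Comparing the volume of the branch divisor with that of $X$ is the strategy of \cite{Ma,Mae}, and this section replaces the volume formulae used there. Our commutator arguments go back to Zassenhaus and Margulis \cite{BK,BGS}. For real hyperbolic reflection groups of fixed dimension, neighbourhoods of mirrors and the Margulis lemma were used in \cite{Rai,FH}.

In section \ref{SecBranch} we deal with quasi-reflections of large order. In pinched curvature we prove an approximate form of the Duistermaat-Heckman formula \cite{DH} for such an element, using a bounded primitive as in \cite{Gro}.

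In section \ref{SecKod} we construct pluricanonical forms. We call the K\"ahler form $\omega$ {\em polarised} if a positive multiple of it is the curvature of a $\Gamma$-equivariant hermitian holomorphic line bundle. This holds for K\"ahler-Einstein metrics of negative Ricci curvature. We write $K_X$ for the canonical divisor of the underlying variety, not of the orbifold. The main result is:

\begin{main}
Let $X=\Gamma\bs M$ be a compact K\"ahler orbifold of dimension $n\geq2$ with $-1\leq\sec\leq0$ and $\Ric\leq-R$.
\begin{itemize}
\item[(i)] There is an absolute constant $C$ such that $K_X\cdot[\omega]^{n-1}>0$ if $R\geq C\log n$. In particular $X$ is then not Fano, not Calabi-Yau and not toric.
\item[(ii)] If $\omega$ is polarised, $\sec\leq-a^2<0$ and $n\geq n_0(a)$, then $K_X$ is big. Hence $X$ is of general type if it has canonical singularities.
\item[(iii)] Let $\omega$ be polarised and $\Ric\geq-\Lambda R$. Suppose that for each $g\in\Gamma$ of finite order with Reid-Tai sum $\Sigma(g)<1$ at most $m$ elements of $\Gamma$ act trivially on the fixed locus of $g$. If $R\geq C(\Lambda,m)\log n$, then $X$ is of general type.
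\end{itemize}
\end{main}

Parts (i) and (ii) impose no condition on $\Gamma$ beyond discreteness and cocompactness. They are K\"ahler counterparts, in variable curvature, of Vinberg's theorem that compact hyperbolic Coxeter polytopes exist only in bounded dimension \cite{Vin}. The additional hypotheses needed for general type are local, and are of the kind verified in \cite{Beh}. We have not been able to remove them: non-canonical singularities with unbounded isotropy are not covered. We do not treat cusps, and we have not computed the constants.

\section{Definitions and first estimates}\label{SecDef}
Let $(M,\omega)$ be a simply connected complete K\"ahler manifold of complex dimension $n\geq2$ with
$$-1\leq\sec\leq0,\qquad \Ric\leq-R<0.$$
Let $\Gamma$ be a discrete cocompact group of holomorphic isometries and $X:=\Gamma\bs M$. Every compact K\"ahler orbifold with these curvature bounds is of this form \cite{BH}, and $X$ is a normal projective variety \cite{Bai}.

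We use the following facts freely \cite{BGS,BH}. A finite subgroup of $\Gamma$ has a fixed point. Its fixed locus is a connected totally geodesic complex submanifold, along which the differentials of the elements are parallel. For $s\in\Gamma$ of finite order the centraliser $Z(s)$ acts cocompactly on the fixed locus $F(s)$.

Volumes of quotients are taken in the orbifold sense, i.e.\ we divide the volume of a fundamental domain by the order of the kernel of the action. We put
$$v(s):=\vol(Z(s)\bs F(s)).$$
The letters $C,c$ denote positive constants that may change from line to line. Until section \ref{SecKod} neither they nor the constants in $O(\cdot)$ depend on $n$, $R$, $M$ or $\Gamma$. The norm of a matrix is its operator norm.

\subsection{Small isometries}
The canonical form and the connection form identify each tangent space of the unitary frame bundle of $M$ with $\CC^n\oplus\mathfrak u(n)$. The norm $|w|+\|A\|$ on this space defines an invariant Finsler metric on the frame bundle.

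\begin{definition}
For $\gamma\in\Gamma$ and $x\in M$ let $|\gamma|_x$ be the distance between $\phi$ and $\gamma\phi$, where $\phi$ is any unitary frame at $x$. Let $t(\gamma):=\exp_x\inv(\gamma x)$, and let $u(\gamma)\in U(T_xM)$ be $d_x\gamma$ followed by parallel transport along the geodesic from $\gamma x$ to $x$. Put $\ell(\gamma):=(t(\gamma),u(\gamma)-1)$.
\end{definition}

Clearly $|\gamma\inv|_x=|\gamma|_x$, $|\alpha\beta|_x\leq|\alpha|_x+|\beta|_x$ and $|\beta\alpha\beta\inv|_{\beta x}=|\alpha|_x$. We omit $x$ if it is fixed. We write $[\alpha,\beta]=\alpha\inv\beta\inv\alpha\beta$ for isometries and $[A,B]=AB-BA$ for matrices.

\begin{lemma}\label{LemMotions}
\begin{itemize}
\item[(i)] $|\gamma|_y\leq e^{2d(x,y)}|\gamma|_x$.
\item[(ii)] If $\alpha$ and $\beta$ move $x$ by at most $2$, then
\begin{align*}
t(\alpha\beta)&=t(\alpha)+u(\alpha)t(\beta)+O(|t(\alpha)||t(\beta)|),\\
u(\alpha\beta)&=u(\alpha)u(\beta)+O(|t(\alpha)||t(\beta)|),
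\end{align*}
and $c\,\|\ell(\alpha)-\ell(\beta)\|\leq|\alpha\inv\beta|\leq C\,\|\ell(\alpha)-\ell(\beta)\|$. In particular
\begin{equation}\label{EqAdd}
\ell(\alpha\beta)=\ell(\alpha)+\ell(\beta)+O(|\alpha||\beta|).
\end{equation}
\item[(iii)] If $|\alpha|,|\beta|\leq\frac12$, then $|[\alpha,\beta]|\leq C|\alpha||\beta|$ and
$$u([\alpha,\beta])-1=[u(\alpha),u(\beta)]+O\big(|t(\alpha)||t(\beta)|+|\alpha||\beta|(|\alpha|+|\beta|)\big).$$
\end{itemize}
\end{lemma}
\begin{proof}
These are standard estimates, cf.\ \cite{BK}. We indicate why $n$ does not enter. The curvature bounds give $\|\Rm(w,w')\|\leq2|w||w'|$. By the structure equations, the bracket of two constant vector fields on the frame bundle has norm at most twice the product of their norms. So the flow of a constant horizontal unit field for time $d$ is $e^{2d}$-Lipschitz. This flow commutes with $\gamma$, which proves (i).

The holonomy around a disc of area $A$ differs from $1$ by at most $2A$. Applying this and the usual estimates for Jacobi fields to the triangle $x,\alpha x,\alpha\beta x$ gives the product formulae. The same estimates show that the trivialisation of the frame bundle over the ball of radius $10$ by $\exp_x$ and radial parallel transport is bi-Lipschitz with absolute constants. This proves (ii).

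By (ii) we have $\ell(\alpha\beta)-\ell(\beta\alpha)=O(|\alpha||\beta|)$, which is the first claim of (iii). The second follows by applying (ii) to both sides of $\alpha\beta=(\beta\alpha)[\alpha,\beta]$.
\end{proof}

\subsection{Growth of volume}
Let $N$ be a simply connected complete Riemannian manifold with $-1\leq\sec\leq0$ and $\Ric\leq-R'\leq0$. Let $E\subset N$ be closed, convex and non-empty. Let $\Phi_\tau$ be the map that moves a point of $N-E$ by the distance $\tau$ away from $E$, along the geodesic coming from the nearest point of $E$. It is injective and commutes with the isometries preserving $E$.

\begin{lemma}\label{LemGrowth}
The map $\Phi_\tau$ multiplies volumes by at least $(\cosh\tau)^{R'}$.
\end{lemma}
\begin{proof}
The distance from $E$ is convex and locally $C^{1,1}$ on $N-E$, so $\Phi_\tau$ is locally Lipschitz. At almost every point its Jacobian is $\exp\int_0^\tau\tr S$. Here $S'+S^2=K$ and $S(0)\geq0$, where $K$ is minus the curvature operator along the geodesic. Thus $0\leq K\leq1$ and $\tr K\geq R'$. Let $S_0$ be the solution with $S_0(0)=0$. Riccati comparison \cite{EH} gives $S\geq S_0$ and $0\leq S_0(r)\leq\tanh r$. Hence $(\tr S_0)'\geq R'-\tanh r\cdot\tr S_0$, and so $\tr S_0\geq R'\tanh r$. Now integrate.
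\end{proof}

\section{The fixed loci}\label{SecFix}
We fix $m\geq2$. In this section all constants may depend on $m$.

\begin{definition}
Let $\sS=\sS_m$ be the set of elements $s\neq1$ of finite order such that $F(s)$ has complex codimension at most $m$ and is fixed pointwise by at most $m$ elements of $\Gamma$. For $s\in\sS$ let
$$\rho_s(x):=\min\{|s\inv s'|_x;\ s'\in\sS,\ s'\neq s\}\in(0,\infty].$$
\end{definition}

The set $\sS$ is invariant under conjugation, and
\begin{equation}\label{EqRho}
\rho_{\gamma s\gamma\inv}(\gamma x)=\rho_s(x),\qquad\rho_s(y)\leq e^{2d(x,y)}\rho_s(x).
\end{equation}

\subsection{Most points of a fixed locus are isolated}
The function $\rho_s$ has no uniform positive lower bound, as large dihedral groups show. We first prove that it is rarely small.

\begin{lemma}\label{LemNeighbours}
There is $\eta_0>0$ with the following property. If $s\in\sS$, $z\in F(s)$ and $\rho:=\rho_s(z)\leq\eta_0$, then at most $C$ elements $s'\in\sS$ satisfy $|s\inv s'|_z\leq e^4\rho$.
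\end{lemma}
\begin{proof}
All quantities are taken at $z$. Write the elements in question as $s_i=s\sigma_i$, so that $|\sigma_i|=O(\rho)$. Put $q:=m!$. Decompose $T_zM=T\oplus N$ into the tangent and normal spaces of $F(s)$. Let $\fp$ be the real vector space of skew-hermitian matrices that map $T$ to $N$ and $N$ to $T$.

(1) {\em Every $\gamma\in\Gamma$ with $|\gamma|<\rho/2$ commutes with $s$.} Indeed $\gamma s\gamma\inv\in\sS$ and $|s\inv\gamma s\gamma\inv|\leq2|\gamma|<\rho$.

(2) {\em For $i\neq j$ we have $\|\ell(\sigma_i)-\ell(\sigma_j)\|\geq c\rho$.} Put $\gamma:=s_i\inv s_j=\sigma_i\inv\sigma_j$. It suffices to show $|\gamma|\geq\rho/2$. Otherwise $\gamma$ commutes with $s$. For $k\leq q$ we can write $s_i^k=\sigma s^k$ with $|\sigma|=O(\rho)$. Hence $\ell(s_i^k\gamma s_i^{-k})=\ell(\gamma)+O(\rho|\gamma|)$ by Lemma \ref{LemMotions}(iii). Now (\ref{EqAdd}) and
$$1=(s_i\gamma)^q=\prod_{k=1}^qs_i^k\gamma s_i^{-k}$$
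give $q\ell(\gamma)=O(\rho|\gamma|)$. For small $\eta_0$ this forces $\gamma=1$, a contradiction.

(3) In the same way $(s\sigma_i)^q=1$ gives $\sum_{k=1}^q\ell(s^k\sigma_is^{-k})=O(\rho^2)$. As $u(s)$ is the identity on $T$, the $T$-component of $t(\sigma_i)$ and the $(T,T)$-block of $u(\sigma_i)-1$ are $O(\rho^2)$. Moreover $u(\sigma_i)-1$ is skew-hermitian up to $O(\rho^2)$.

Let $\eps>0$ be a small constant, chosen below, and let $\eta_0\leq\eps$. Since $\dim N\leq m$, we can divide the indices into $C(\eps)$ classes such that, within a class, the $N$-components of the $t(\sigma_i)$ and the $(N,N)$-blocks of the $u(\sigma_i)$ differ by at most $\eps\rho$. Consider one class, containing the index $0$, and put $\alpha_i:=\sigma_0\inv\sigma_i$. By (\ref{EqAdd}) and (2) we get, for small $\eps$,
$$\ell(\alpha_i)=(0,\rho A_i)+O(\eps\rho),\qquad A_i\in\fp,\quad\|A_i\|\leq C,\quad\|A_i-A_j\|\geq c_1\ \ (i\neq j),$$
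with constants independent of $\eps$.

(4) Let $\kappa:=[[\alpha_i,\alpha_j],\alpha_i]$. Using Lemma \ref{LemMotions}(iii) twice we find $|\kappa|=O(\rho^3)$ and
$$u(\kappa)-1=\rho^3[[A_i,A_j],A_i]+O(\eps\rho^3).$$
By (1) the element $\kappa$ preserves $F(s)$, so $u(\kappa)$ preserves $T$ and $N$. The triple bracket lies in $\fp$, so it is $O(\eps)$. As $A_j$ has rank at most $2m$,
$$\|[A_i,A_j]\|^2\leq-\tr([A_i,A_j]^2)=-\tr([[A_i,A_j],A_i]A_j)=O(\eps).$$

(5) Any $m+1$ commuting elements of $\fp$ are linearly dependent over $\mathbb R$, because the Grassmannian with tangent space $\fp$ is a symmetric space of rank at most $m$. Any $m+1$ elements of $\fp$ are supported on a subspace of dimension at most $m(m+2)$ that contains $N$. By compactness we can therefore fix $\eps=\eps(m)$ so small that there are no $m+1$ of the $A_i$, each at distance at least $c_1/4$ from the span of the preceding ones. So all $A_i$ lie within $c_1/4$ of a real subspace of dimension at most $m$. They are bounded and $c_1$-separated, hence their number is bounded.
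\end{proof}

\begin{lemma}\label{LemHalf}
There is $\eta>0$ such that for $R\geq C$ and all $s\in\sS$
$$\vol\big(Z(s)\bs\{y\in F(s);\ \rho_s(y)\geq\eta\}\big)\geq\tfrac12v(s).$$
\end{lemma}
\begin{proof}
Let $R>2m$. The Ricci curvature of $F:=F(s)$ is at most $-(R-2m)$. Choose $\eta\leq e^{-2}\eta_0$ so small that $|\sigma|_y\geq\eta$ for every $\sigma\neq1$ of order at most $m$ that fixes $y$. For $s'\in\sS-\{s\}$ put
$$Y_{s'}:=\{y\in F;\ |s\inv s'|_y=\rho_s(y)<\eta\}.$$
These sets cover the part of $F$ where $\rho_s<\eta$.

Suppose $Y_{s'}\neq\emptyset$ and consider the convex function $f(y):=d(y,s'y)$ on $F$. We claim that the convex set $\{f=\inf f\}$ has measure zero. Otherwise it has an interior point $y$. If $f(y)=0$, then $s'$ fixes $F$ pointwise, and $Y_{s'}=\emptyset$ by the choice of $\eta$. If $f(y)>0$, let $e$ be the unit vector at $y$ pointing to $s'y$. Move $y$ along a geodesic of $F$ with tangent $w$. The energy of the geodesic from $y$ to $s'y$ stays constant, so the second variation formula gives $\langle\Rm(w,e)e,w\rangle=0$. This holds for all $w\in T_yF$, so $\Ric(e,e)\geq-2m$, a contradiction.

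For $\delta>0$ let $\Phi^{s'}$ be the map $\Phi_1$ on $F$ for the convex set $E_{s'}:=\{f\leq\inf f+\delta\}$. If $z\in\Phi^{s'}(Y_{s'}-E_{s'})$, then $\rho_s(z)\leq\eta_0$ and $|s\inv s'|_z\leq e^4\rho_s(z)$ by Lemma \ref{LemMotions}(i). By Lemma \ref{LemNeighbours} a point lies in at most $C$ of these images. The construction is $Z(s)$-equivariant. We apply Lemma \ref{LemGrowth}, sum over the $Z(s)$-orbits of $s'$ and let $\delta\to0$. This gives
$$\vol(Z(s)\bs\{y\in F;\ \rho_s(y)<\eta\})\leq C(\cosh1)^{2m-R}v(s).\qedhere$$
\end{proof}

\subsection{The number of fixed loci near a point}
We keep this $\eta$ and define
$$\sS(x,r,\eta'):=\{s\in\sS;\ d(x,F(s))\leq r,\ \rho_s(x)\geq\eta'\}.$$

\begin{lemma}\label{LemFinite}
For every $k$ there are $r_k>0$ and $q_k$, depending only on $k$ and $m$, such that any set of at most $k$ elements of $\sS(x,r_k,\eta/4)$ generates a group of order at most $q_k$.
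\end{lemma}
\begin{proof}
Let $s_1,\dots,s_k\in\sS(x,r,\eta/4)$. Transport the normal space of $F(s_i)$ from the nearest point to $x$. These spaces span a subspace $V\subset T_xM$ of dimension at most $km$. A word $\gamma$ of bounded length in the $s_i$ has $t(\gamma)=O(r)$, and $u(\gamma)$ is within $O(r)$ of $U(V)\times\{1\}$.

Let $\mathcal C_l$ be the set of conjugates of $s_i$ by words of length at most $l$. If $r$ is small in terms of $l$, then (\ref{EqRho}) shows $|\alpha\inv\beta|_x\geq\eta/8$ for distinct $\alpha,\beta\in\mathcal C_l$. So $\mathcal C_l$ yields a $c\eta$-separated subset of $U(V)$, and $\#\mathcal C_l\leq Q$ with $Q$ independent of $l$. Choose $r$ for $l=Q$. Then $\mathcal C_l=\mathcal C_{l+1}$ for some $l<Q$, so $s_i$ has at most $Q$ conjugates in $\langle s_1,\dots,s_k\rangle$.

This group is thus generated by a conjugation invariant set of at most $kQ$ elements of order at most $m$. Equal letters in a word can be moved together by conjugating the other letters. Hence no letter occurs $m$ times in a shortest word, and the order of the group is bounded. (This is Dietzmann's lemma.)
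\end{proof}

\begin{proposition}\label{PropCount}
There is $r\in(0,\frac14]$ such that $\#\sS(x,r,\eta/2)\leq Cn^C$ for all $x\in M$.
\end{proposition}
\begin{proof}
If $g$ fixes a point $p$, let $\Delta_g$ be the operator $2-g-g\inv=(g-1)^*(g-1)$ on $T_pM$. It satisfies $0\leq\Delta_g\leq4$, and its image is the normal space of $F(g)$. If $g$ and $h$ have a common fixed point, then $\tr(\Delta_g\Delta_h)\geq0$ does not depend on the choice of that point. We call $g$ and $h$ {\em disjoint} if this trace is $0$, i.e.\ if the normal spaces are orthogonal. Disjoint elements commute.

We fix the constants in the following order. There are finitely many groups of order at most $q_4$, each with finitely many irreducible representations. So there is $\delta\in(0,1]$ such that in any such group
\begin{equation}\label{EqGap}
\tr(\Delta_g\Delta_h)=0\quad\text{or}\quad\tr(\Delta_g\Delta_h)\geq\delta.
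\end{equation}
Put $b:=\lfloor16m/\delta\rfloor$ and $\eps:=\delta/32m$. Choose $N$ such that among any $N$ unitary matrices of the same size at most $8mb/\eps$ there are two at distance at most $\sqrt\eps$. Let $r^+$ be the minimum of the $r_k$ for $k\leq N+2b+3$, and put
$$S^+:=\sS(x,r^+,\eta/4),\qquad S:=\sS(x,r,\eta/2).$$
Any $N$ elements of $S$ generate a finite group whose elements move $x$ by at most $2q_Nr$. By (\ref{EqRho}) we can choose $r$ so small that all conjugates of these $N$ elements within this group lie in $S^+$.

Let $\sA:=\{s\inv s';\ s,s'\in S^+,\ s\neq s'\}$. For $h\in\sA$ the operator $\Delta_h$ has rank at most $2m$. Choose a maximal family $h_1,\dots,h_l$ of pairwise disjoint elements of $\sA$. It generates a finite abelian group. At a fixed point of this group the normal spaces are non-zero and orthogonal, so $l\leq n$.

For $s\in S$ let $I(s)$ be the set of $i$ such that $s$ and $h_i$ are not disjoint. Then $\#I(s)\leq b$. Indeed, $s$ and any $b+1$ of the $h_i$ have a common fixed point by Lemma \ref{LemFinite}. There the sum of these $\Delta_{h_i}$ is at most $4$, so $\sum\tr(\Delta_s\Delta_{h_i})\leq16m<(b+1)\delta$.

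There are at most $(n+1)^b$ possible sets $I(s)$. It remains to show that no $N$ distinct elements $s_1,\dots,s_N\in S$ have the same set $I$. Suppose they do, and let $W$ be the finite group they generate. For $i\notin I$ the group $W$ and $h_i$ have a common fixed point, and every $s_j$ acts trivially on the normal space of $F(h_i)$. So all elements of $W$ are disjoint from $h_i$.

We now work at a common fixed point of $W$ and the $h_i$ with $i\in I$. Put
$$P:=\sum_{i\in I}\Delta_{h_i},\qquad\overline P:=\frac1{\#W}\sum_{w\in W}w\inv Pw.$$
Then $0\leq\overline P\leq4$ and $\tr\overline P\leq8mb$. The sum $V$ of the eigenspaces of $\overline P$ with eigenvalue at least $\eps$ is $W$-invariant and has dimension at most $8mb/\eps$. By the choice of $N$ there is $g=s_j\inv s_k\neq1$ with $\Delta_g\leq\eps$ on $V$. Estimating on $V$ and $V^\perp$ separately we get
$$\frac1{\#W}\sum_{w\in W}\tr(P\Delta_{wgw\inv})=\tr(\overline P\Delta_g)\leq8m\eps+8m\eps<\delta.$$
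So $h:=wgw\inv$ satisfies $\tr(P\Delta_h)<\delta$ for some $w\in W$. By the choice of $r$ we have $h\in\sA$. By (\ref{EqGap}) the element $h$ is disjoint from $h_i$ for $i\in I$, and therefore for all $i$. This contradicts the maximality of the family.
\end{proof}

\begin{theorem}\label{ThmFix}
For $R\geq C$ we have
$$\sum_sv(s)\leq Cn^Ce^{-cR}\vol(X),$$
where $s$ runs through the conjugacy classes in $\sS_m$, and $C,c$ depend only on $m$.
\end{theorem}
\begin{proof}
Let $r$ be as in Proposition \ref{PropCount}. Let $T_s(r')$ be the set of points within distance $r'$ of $F(s)$ whose nearest point $y\in F(s)$ has $\rho_s(y)\geq\eta$. The normal exponential map does not decrease volume. So Lemma \ref{LemHalf} gives $\vol(Z(s)\bs T_s(r/2))\geq c\,v(s)$, and Lemma \ref{LemGrowth} gives
$$\vol(Z(s)\bs T_s(r))\geq c\,(\cosh\tfrac r2)^R\,v(s).$$
If $x\in T_s(r)$, then $s\in\sS(x,r,\eta/2)$ by (\ref{EqRho}). Hence the sum of the left hand sides is at most $\int_X\#\sS(x,r,\eta/2)\leq Cn^C\vol(X)$.
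\end{proof}

\section{The branch divisor}\label{SecBranch}
A {\em mirror} is the fixed locus $H$ of a quasi-reflection. Its pointwise stabiliser is cyclic, say of order $m_H$. Let $s_H$ be the generator that rotates the normal line by $2\pi/m_H$. Then $Z(s_H)$ is the stabiliser of $H$. We choose representatives $H_i$ of the $\Gamma$-orbits of mirrors and write $m_i$ and $s_i$ for their data. The component of the branch divisor below $H_i$ has volume $m_iv(s_i)$. By Lemma \ref{LemMotions}(i),
\begin{equation}\label{EqTube}
|s_H|_x\leq\frac{2\pi}{m_H}e^{2d(x,H)}.
\end{equation}

Fix an absolute constant $\eps_0\leq\frac12$ such that $|[\alpha,\beta]|\leq\frac12\min(|\alpha|,|\beta|)$ whenever $|\alpha|,|\beta|\leq\eps_0$. Put
$$T_H:=\{x\in M;\ |s_H|_x\leq\eps_0\}.$$

\begin{lemma}\label{LemOverlap}
$\sum_{m_i>12}\vol(Z(s_i)\bs T_{H_i})\leq n\vol(X)$.
\end{lemma}
\begin{proof}
Let $x\in T_H\cap T_{H'}$ with $m_H,m_{H'}>12$. Iterated commutators of $s_H$ and $s_{H'}$ tend to $1$, so they are eventually trivial. Hence these two elements generate a nilpotent group, which is finite as they have finite order. At a fixed point both differentials are within $2\pi/13<\frac12$ of $1$. Two such elements of a finite unitary group commute, by Frobenius' lemma from the proof of Jordan's theorem. So the $s_H$ with $x\in T_H$ and $m_H>12$ generate a finite abelian group. At a fixed point of it their normal lines are orthogonal. Thus $x$ lies in at most $n$ of these sets $T_H$.
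\end{proof}

\begin{theorem}\label{ThmBranch}
There are absolute constants $C,c$ such that for $R\geq C$
$$\sum_im_iv(s_i)\leq Cn^Ce^{-cR}\vol(X).$$
\end{theorem}
\begin{proof}
Choose $m_0\geq12$ with $2\pi e^4/\sqrt{m_0}\leq\eps_0$. The mirrors with $m_i\leq m_0$ are covered by Theorem \ref{ThmFix}. For $m_i>m_0$ the set $T_{H_i}$ contains the tube of radius $2+\frac14\log m_i$, by (\ref{EqTube}). The tube of radius $1$ has volume at least $\pi v(s_i)$, and $\cosh(1+\tau)\geq e^\tau$. So Lemma \ref{LemGrowth} gives $\vol(Z(s_i)\bs T_{H_i})\geq m_i^{R/4}v(s_i)$. Now apply Lemma \ref{LemOverlap}.
\end{proof}

\subsection{Quasi-reflections of large order}
The number of conditions that a mirror imposes on pluricanonical forms can grow like $m_i^nv(s_i)$. The exponent $R/4$ obtained above is too small for this. The next result reaches the exponent $n$ by using the symplectic form.

\begin{proposition}\label{PropDH}
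Suppose $\sec\leq-a^2<0$. There are $c_2>0$ and $m_1$, depending only on $a$, such that every mirror with $m_H>m_1$ satisfies
$$\vol(Z(s_H)\bs T_H)\geq(c_2m_H)^n\,v(s_H).$$
\end{proposition}
\begin{proof}
Constants may now depend on $a$. Write $s=s_H$, $\theta=2\pi/m_H$ and $d=d(\cdot,H)$. Let $p:M\to H$ be the nearest point projection, and let $\xi(x):=\exp_x\inv(sx)$. All objects below are $Z(s)$-invariant, and volumes are taken modulo $Z(s)$.

(1) {\em A bounded primitive.} Let $\gamma$ be a unit speed geodesic normal to $H$, and $J\perp\gamma'$ the Jacobi field of a variation through such geodesics. Comparison gives $|J(r)|\leq|J(d)|\cosh(ar)/\cosh(ad)$ for $r\leq d$. Hence $\|dp\|\leq1/\cosh(ad)$. The geodesic homotopy from $p$ to the identity produces a $1$-form $\lambda$ with $\lambda(\gamma')=0$ and $\lambda(J(d))=\int_0^d\omega(\gamma',J)\,dr$. It satisfies
$$d\lambda=\omega-p^*\omega,\qquad|\lambda|\leq1/a.$$
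Similarly, the cone with vertex $p(x)$ over the segment $[x,sx]$ has area at most $|\xi(x)|/a$. The holonomy estimate then gives
\begin{equation}\label{EqNorm}
|s|_x\leq\theta+C|\xi(x)|.
\end{equation}

(2) {\em An approximate Hamiltonian.} Let $h(x)$ be the integral of $\omega$ over the triangle $p(x),x,sx$. The sides at $p(x)$ correspond under $s$. So $h(x)$ is the integral over $[x,sx]$ of any $s$-invariant primitive of $\omega$, and $h$ is smooth. Varying $x$ gives $dh(w)=\int_0^1\omega(J,\sigma')$, where $\sigma$ parametrises $[x,sx]$ and $J$ is the Jacobi field with end values $w$ and $ds(w)$. Define the vector field $\Xi$ by $dh=\omega(\cdot,\Xi)$. Where $|s|_x\leq\frac12$, the Jacobi equation gives
\begin{equation}\label{EqXi}
\Xi=\xi+O(|\xi||s|_x),\qquad\|\nabla\xi\|=O(|s|_x).
\end{equation}
The curve $p([x,sx])$ is a loop of length at most $|\xi(x)|$. By Stokes' theorem we get, in the same region,
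\begin{equation}\label{EqH}
h(x)=\int_{[x,sx]}\lambda+O(|\xi|^2),\qquad\text{so}\qquad|h|\leq C|\xi|\leq C\theta e^{2d}.
\end{equation}

(3) {\em Sublevel sets.} Near $H$ we have $h=\frac12d^2\sin\theta+O(d^3)$. Let $U_t$ be the component of $\{h\leq t\}$ that contains $H$. For very small $t>0$ it is a tube on which $|\xi|\leq\theta$. We follow its boundary along the flow of $\nabla h/|\nabla h|^2$.

While $|s|_x$ is small, (\ref{EqXi}) shows that $h$ increases by at least $|\xi|/2$ per unit length. By (\ref{EqNorm}) and (\ref{EqXi}) the function $|\xi|$ changes by at most $C(\theta+|\xi|)$ per unit length. Therefore $|\xi|\leq\theta+Ch$ and
\begin{equation}\label{EqSmall}
|s|_x\leq C(\theta+h(x))
\end{equation}
along the flow. Also $|\nabla h|\geq ch$ by (\ref{EqH}). If $m_1$ is large, it follows that the flow continues up to a level $t_1>0$ depending only on $a$. For $t\leq t_1$ the set $U_t$ is cocompact, has smooth boundary, satisfies (\ref{EqSmall}) and lies in $T_H$.

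(4) {\em A differential inequality.} Put
$$V(t):=\vol(U_t),\qquad W(t):=\int_{U_t}\tanh^2(ad).$$
Let $\mu_t$ be the hypersurface measure on $\partial U_t$ divided by $|\nabla h|$. It has total mass $V'(t)$ and is invariant under the Hamiltonian flow of $\Xi$. The bound for $dp$ and Stokes' theorem give
$$nW(t)\leq\int_{U_t}(\omega-p^*\omega)\wedge\frac{\omega^{n-1}}{(n-1)!}=\int_{\partial U_t}\lambda(\Xi)\,d\mu_t.$$
By invariance we may replace $\lambda(\Xi)(x)$ by the integral of $\lambda$ along the flow line of $\Xi$ through $x$ for unit time. Let $t\geq\theta$. By (\ref{EqXi}) and (\ref{EqSmall}) this arc has length $O(t)$ and ends within $O(t^2)$ of $sx$. Since $\lambda$ and $d\lambda$ are bounded, the integral differs from $\int_{[x,sx]}\lambda$ by $O(t^2)$. By (\ref{EqH}) it equals $t+O(t^2)$. Thus
$$nW(t)\leq(t+Ct^2)V'(t).$$
On $\partial U_t$ we have $\tanh^2(ad)\geq1-4e^{-2ad}\geq1-C(\theta/t)^a$, again by (\ref{EqH}). For a large constant $A$ we obtain
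$$(\log W)'(t)\geq\frac nt\Big(1-C(\theta/t)^a-Ct\Big),\qquad A\theta\leq t\leq t_1.$$
We may assume $A\theta\leq t_1$. Both error terms have bounded integral against $dt/t$ over this interval. So $W(t_1)\geq(c/\theta)^nW(A\theta)$.

(5) If $A$ is large, then $h<A\theta$ on the connected set $\{d\leq2\}$ by (\ref{EqH}). This set therefore lies in $U_{A\theta}$. Its part with $d\geq1$ gives $W(A\theta)\geq3\pi\tanh^2(a)\,v(s)$. As $\vol(T_H)\geq W(t_1)$, the result follows.
\end{proof}

\section{The canonical divisor}\label{SecKod}
The pull-back of $K_X$ to $M$ is $K_M-\sum_H(m_H-1)H$. This already gives part (i) of the main theorem.

\begin{theorem}
There is an absolute constant $C$ such that $K_X\cdot[\omega]^{n-1}>0$ if $R\geq C\log n$. In particular $-K_X$ is not pseudoeffective.
\end{theorem}
\begin{proof}
The first Chern form of $K_M$ is at least $R\omega/2\pi$. Hence
$$\frac{K_X\cdot[\omega]^{n-1}}{(n-1)!}\geq\frac{nR}{2\pi}\vol(X)-\sum_i(m_i-1)v(s_i),$$
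which is positive by Theorem \ref{ThmBranch}.
\end{proof}

\subsection{Vanishing conditions}
From now on $\omega$ is polarised and $R\geq4\pi$. Choose a rational power $D$ of the polarising bundle with first Chern form $\mu\omega$, where
$$R/4\pi\leq\mu<R/2\pi.$$
Then $K_M\otimes D\inv$ is positive. Let $k$ be large and so divisible that $D^k$ descends to a line bundle on $X$. Error terms in $k$ may depend on $X$. The space of invariant sections of $D^k$ has dimension
\begin{equation}\label{EqDim}
(k\mu)^n\vol(X)+O(k^{n-1}).
\end{equation}

\begin{lemma}\label{LemConditions}
Up to $O(k^{n-1})$, the number of linear conditions for an invariant section of $D^k$
\begin{itemize}
\item[(i)] to vanish to order $km$ along $F(s)$, where $s\in\sS_m$, $m<n$ and $\Ric\geq-\Lambda R$, is at most $m^{m+1}e^{2\Lambda m}(k\mu)^nv(s)$;
\item[(ii)] to vanish to order $km_i$ along $H_i$ is at most $(1+m_i/\mu)^n(k\mu)^nv(s_i)$.
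\end{itemize}
\end{lemma}
\begin{proof}
Let $F=F(s)$ have codimension $e$ and normal bundle $N$, and let $P\to F$ be the bundle of lines in $N$. A section that vanishes to order $j$ along $F$ has its leading term in
$$H^0(F,D^k\otimes\Sym^jN^*)^{Z(s)}=H^0(P,D^k\otimes\sO(j))^{Z(s)}.$$
Let $\vartheta$ be the first Chern form of $\sO(1)$. At the line spanned by a unit vector $\nu$ it is the direct sum of the Fubini-Study form of the fibre and a form $\vartheta_\nu$ on $TF$. As $F$ is totally geodesic, $\vartheta_\nu$ is $-1/2\pi$ times the bisectional curvature of $M$ with $\nu$. Therefore
$$0\leq\vartheta_\nu\leq\omega/\pi,\qquad\tr_\omega\vartheta_\nu\leq-\Ric(\nu,\nu)/2\pi.$$

For large $k$ the bundle $D^k\otimes\sO(j)\otimes K_P\inv$ is positive for all $j\geq0$. We apply Kodaira vanishing and the Riemann-Roch theorem on the compact orbifold $Z(s)\bs P$ \cite{Bai,Kaw}. Uniformly for $j=O(k)$, the space of leading terms has dimension at most
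$$q\int_{Z(s)\bs P}\frac{(k\mu\omega+j\vartheta)^{n-1}}{(n-1)!}+O(k^{n-2}),$$
where $q$ is the order of the pointwise stabiliser of $F$.

In case (i) we have $q\leq m$ and $j<km$. Moreover
$$\det\Big(1+\frac{j}{k\mu}\vartheta_\nu\Big)\leq\exp\Big(\frac{m\Lambda R}{2\pi\mu}\Big)\leq\exp(2\Lambda m).$$
So the main term is at most $m(km)^{e-1}(k\mu)^{n-e}\exp(2\Lambda m)v(s)$. Summing over $j$ gives (i), because $e\leq m$ and $\mu\geq1$.

In case (ii) we have $P=H_i$ and $q=m_i$. Invariance under $s_i$ forces $m_i$ to divide $j$. So only $k$ values of $j$ contribute, each at most $m_i(k\mu+km_i/\pi)^{n-1}v(s_i)$. This gives (ii).
\end{proof}

We can now prove part (ii) of the main theorem.

\begin{theorem}\label{ThmBig}
Let $\omega$ be polarised and $-1\leq\sec\leq-a^2<0$. If $n\geq n_0(a)$, then $K_X$ is big. If in addition $X$ has canonical singularities, then it is of general type.
\end{theorem}
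\begin{proof}
We can take $R=(2n-1)a^2$ and $\Lambda=a^{-2}$. Fix an integer $m\geq\max(m_1,12,4/c_2)$, and let $n$ be so large that $n>m$ and $\mu\geq4/c_2$. For $m_i>m$ we have $1+m_i/\mu\leq c_2m_i/2$. Proposition \ref{PropDH} and Lemma \ref{LemOverlap} give
$$\sum_{m_i>m}(1+m_i/\mu)^nv(s_i)\leq2^{-n}n\vol(X).$$
To the remaining mirrors we apply Lemma \ref{LemConditions}(i) and Theorem \ref{ThmFix}. For $n\geq n_0(a)$ and large $k$ the total number of conditions is less than (\ref{EqDim}). Hence there is an invariant section $f\neq0$ of $D^k$ that vanishes to order $km_H$ along every mirror $H$. Multiplication by $f^l$ embeds
$$H^0(M,(K_M\otimes D\inv)^{kl})^\Gamma$$
into $H^0(X,klK_X)$. The dimension of the former space grows like $l^n$, so $K_X$ is big. If the singularities are canonical, these forms extend to a resolution.
\end{proof}

\subsection{Non-canonical singularities}
Let $g\in\Gamma$ have order $e$, and let $\zeta^{a_1},\dots,\zeta^{a_n}$ be its eigenvalues at a fixed point, where $\zeta=\exp(2\pi i/e)$ and $0\leq a_j<e$. Its {\em Reid-Tai sum} is $\Sigma(g):=\sum_ja_j/e$.

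\begin{definition}
We say that $\Gamma$ satisfies $(\mathrm{RT}_m)$ if for every $g$ of finite order with $\Sigma(g)<1$ the pointwise stabiliser of $F(g)$ has order at most $m$.
\end{definition}

In this case every such $g\neq1$ lies in $\sS_m$, because the codimension of $F(g)$ is at most $\sum a_j<e\leq m$. The following form of the Reid-Tai criterion is proved as in \cite{Tai}.

\begin{lemma}\label{LemRT}
Assume $(\mathrm{RT}_m)$. An invariant section of $K_M^k$ that vanishes to order $km$ along $F(s)$ for all $s\in\sS_m$ defines a holomorphic pluricanonical form on a resolution $Y$ of $X$.
\end{lemma}
\begin{proof}
Let $M'$ be the normalisation of the main component of $M\times_XY$. Consider a general point of a divisor $E\subset M'$. The inertia group of $E$ is cyclic, of order $e$ say. There are local coordinates with $E=\{w=0\}$ in which a generator $g$ acts by $w\mapsto\zeta w$ and the map to $Y$ replaces $w$ by $w^e$. We have to show that the form vanishes to order $k(e-1)$ along $E$, and we may assume $e>1$.

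The element $g$ fixes the image of our point in $M$. Choose coordinates $z_j$ there with $g^*z_j=\zeta^{a_j}z_j$. On $M'$ the function $z_j$ is divisible by $w^{a_j}$. So $dz_1\wedge\dots\wedge dz_n$ vanishes along $E$ to order at least $e\Sigma(g)-1$. This suffices if $\Sigma(g)\geq1$. Otherwise $g\in\sS_m$ and $e\leq m$. Since $E$ maps into $F(g)$, the coefficient of the form vanishes along $E$ to order at least $km$.
\end{proof}

The last theorem is part (iii) of the main theorem.

\begin{theorem}
Let $\omega$ be polarised, $-1\leq\sec\leq0$ and $-\Lambda R\leq\Ric\leq-R$. If $\Gamma$ satisfies $(\mathrm{RT}_m)$ and $R\geq C(\Lambda,m)\log n$, then $X$ is of general type.
\end{theorem}
\begin{proof}
We may assume $m\geq2$. Since $R\leq2n-1$, we have $n>m$ if $C(\Lambda,m)$ is large. Theorem \ref{ThmFix} then gives
$$m^{m+1}e^{2\Lambda m}\sum_sv(s)\leq\tfrac12\vol(X).$$
By Lemma \ref{LemConditions}(i) and (\ref{EqDim}) there is an invariant section $f\neq0$ of some $D^k$ that vanishes to order $km$ along $F(s)$ for all $s\in\sS_m$. By Lemma \ref{LemRT} the products of $f^l$ with the invariant sections of $(K_M\otimes D\inv)^{kl}$ are pluricanonical forms on a resolution of $X$. They form a space whose dimension grows like $l^n$.
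\end{proof}

\begin{remark}
A large dimension cannot replace the lower bound for $R$. Let $M$ be the product of $n$ discs of curvature $-1$, and let $\Gamma$ be the wreath product of a cocompact triangle group with the symmetric group on $n$ letters. The metric is K\"ahler-Einstein with $R=1$, and $X=\Sym^n\PP^1=\PP^n$.
\end{remark}

\begin{thebibliography}{HMY}

\bibitem[Bai]{Bai} W.L.~Baily, {\em On the imbedding of $V$-manifolds in projective space}, Amer. J. Math. 79 (1957), 403--430.

\bibitem[BT]{BT} B.~Bakker, J.~Tsimerman, {\em The Kodaira dimension of complex hyperbolic manifolds with cusps}, Compos. Math. 154 (2018); arXiv:1503.05654.

\bibitem[BGS]{BGS} W.~Ballmann, M.~Gromov, V.~Schroeder, {\em Manifolds of nonpositive curvature}, Progr. Math. 61, Birkh\"auser, 1985.

\bibitem[Beh]{Beh} N.~Behrens, {\em Singularities of ball quotients}, Geom. Dedicata 159 (2012); arXiv:1007.4736.

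\bibitem[BH]{BH} M.R.~Bridson, A.~Haefliger, {\em Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[BK]{BK} P.~Buser, H.~Karcher, {\em Gromov's almost flat manifolds}, Ast\'erisque 81, 1981.

\bibitem[DH]{DH} J.J.~Duistermaat, G.J.~Heckman, {\em On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. 69 (1982), 259--268.

\bibitem[EH]{EH} J.-H.~Eschenburg, E.~Heintze, {\em Comparison theory for Riccati equations}, Manuscripta Math. 68 (1990), 209--214.

\bibitem[FH]{FH} D.~Fisher, S.~Hurtado, {\em A new proof of finiteness of maximal arithmetic reflection groups}, arXiv:2207.00258.

\bibitem[GHS]{GHS} V.A.~Gritsenko, K.~Hulek, G.K.~Sankaran, {\em The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. 169 (2007), 519--567.

\bibitem[Gro]{Gro} M.~Gromov, {\em K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991), 263--292.

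\bibitem[GH]{GH} H.~Guenancia, U.~Hamenst\"adt, {\em K\"ahler-Einstein metrics of negative curvature}, arXiv:2503.02838.

\bibitem[HM]{HM} S.~Horinaga, Y.~Maeda, {\em On the singularities and the Kodaira dimension of unitary Shimura varieties}, arXiv:2609.18146.

\bibitem[HMY]{HMY} S.~Horinaga, Y.~Maeda, T.~Yamauchi, {\em The Kodaira dimension of even-dimensional ball quotients}, arXiv:2507.22203.

\bibitem[Kaw]{Kaw} T.~Kawasaki, {\em The Riemann-Roch theorem for complex $V$-manifolds}, Osaka J. Math. 16 (1979), 151--159.

\bibitem[Ma]{Ma} S.~Ma, {\em On the Kodaira dimension of orthogonal modular varieties}, Invent. Math. 212 (2018); arXiv:1701.03225.

\bibitem[Mae]{Mae} Y.~Maeda, {\em Reflective obstructions of unitary modular varieties}, arXiv:2204.01128.

\bibitem[Rai]{Rai} J.~Raimbault, {\em Coxeter polytopes and Benjamini-Schramm convergence}, arXiv:2209.03002.

\bibitem[ST]{ST} M.~Stover, D.~Toledo, {\em Residual finiteness for central extensions of arithmetic lattices in $\mathrm{PU}(n,1)$}, Michigan Math. J. 72 (2022).

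\bibitem[Tai]{Tai} Y.-S.~Tai, {\em On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. 68 (1982), 425--439.

\bibitem[Vin]{Vin} \`E.B.~Vinberg, {\em Absence of crystallographic groups of reflections in Lobachevski\u\i\ spaces of large dimension}, Trudy Moskov. Mat. Obshch. 47 (1984), 68--102.

\end{thebibliography}

\end{document}
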